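\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{latexsym}
\usepackage{amsmath}

\def\E{\mathbb E}
\def\P{\mathbb P}
\def\Im{\mathop{\rm Im}}
\def\Re{\mathop{\rm Re}}
\def\eps{\varepsilon}
\def\ra{\rightarrow}
\def\bsk{\bigskip}
\def\lan{\langle}
\def\ran{\rangle}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\begin{document}
\title{\large{\bf Absolutely continuous spectrum on the Poisson Galton--Watson tree\\
of mean offspring greater than $e$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{quote}
{\small \begin{center} {\bf Abstract} \end{center}
{\sl Let $L$ be the adjacency operator of a Galton--Watson tree with
Poisson$(d)$ offspring. We prove that for every $d>e$, almost surely on
survival, $L$ has absolutely continuous spectrum, on a set of energies of
density one at zero. Absolutely continuous spectrum was known only for
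sufficiently large $d$. We find a subtree on which $L$ is congruent to
$\Pi+\Pi^*$ with $\Pi$ an isometry, and bound the commutator $[\Pi^*,\Pi]$ by a
positive harmonic function of the energy. The proof covers other offspring
laws, and random edge weights of any strength.}}
\end{quote}

\vspace*{1cm}

\noindent {\bf Introduction}

\bsk
Let $T$ be a Galton--Watson tree with root $o$. The number $N$ of children of a
vertex has generating function $\varphi(s)=\E s^N$ and mean $m$, with
$1<m<\infty$. The notation $v\ra w$ means that $w$ is a child of $v$. The edge
$v\ra w$ carries a weight $t_w>0$. The weights are i.i.d.\ and independent of
the tree, and $\E(\log t)^2<\infty$. We study the operator on $\ell^2(T)$ given by
$$
(L\phi)(v)=\sum_{u:u\ra v}t_v\,\phi(u)+\sum_{w:v\ra w}t_w\,\phi(w).
$$
The main case is $t\equiv1$, when $L$ is the adjacency operator. Let $\mu$ be
the spectral measure of $L$ at the root, and put
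$$
\Gamma(z)=\lan\delta_o,(L-z)^{-1}\delta_o\ran=\int\frac{d\mu(E)}{E-z},
\qquad \Im z>0.
$$
The absolutely continuous part of $\mu$ has density $\pi^{-1}\Im\Gamma(E+i0)$.

Suppose that $N$ is Poisson$(d)$ and $t\equiv1$. Then $\mu_d=\E\mu$ is the
limiting eigenvalue distribution of the Erd\H{o}s--R\'enyi graph $G(n,d/n)$
\cite{BL}. Bauer and Golinelli \cite{BG} predicted that extended states appear
at zero energy when $d$ crosses $e=2.718\ldots$. Our aim is to show that $L$
has absolutely continuous spectrum near zero for all $d>e$.

The hypothesis for a general offspring law is as follows. On $[0,1]$ put
$$
f(x)=\varphi(1-x),\qquad F=f\circ f,\qquad \Psi(s)=\int_0^s\varphi,
$$
$$
M(x)=xf(x)+\Psi(1-x)+\Psi(1-f(x))-\Psi(1),
$$
and let $x_*$ be the unique fixed point of $f$. We assume

\medskip
(C) the maximum of $M$ on $[0,x_*]$ is attained at a single point $x_0$, and
$x_0<x_*$ and $F'(x_0)<1$.

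\medskip
\noindent Under this condition we will show that\par
(i) with positive probability, $\Gamma(i\eps)$ has a limit $i\gamma$ with
$0<\gamma<\infty$, and the numbers $\gamma$ define an isometry $\Pi$ on a
subtree;\par
(ii) an average of the commutator $[\Pi^*,\Pi]$ is bounded by a positive
harmonic function of $z$ which tends to zero as $z=i\eps\ra0$;\par
(iii) on the event in (i), $\Gamma(E+i0)$ is close to $i\gamma$ for most small
real $E$.

\noindent These are Lemma \ref{l4}, Lemma \ref{l5} and Theorem \ref{t7}. With
Lemma \ref{l1} they have the following consequences.\par
(1) For every $d>e$ the Poisson tree has absolutely continuous spectrum, almost
surely on survival. The absolutely continuous part of $\mu_d$ has a density
that is bounded below on a set of Lebesgue density one at zero.\par
(2) For bond percolation with parameter $q$ on the $(K+1)$-regular tree,
$K\geq2$, infinite clusters almost surely have absolutely continuous spectrum
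whenever
\begin{equation}\label{perc}
q>\frac{(K+1)^{K-1}}{K^K}.
\end{equation}
The right side is $3/4$ for $K=2$, and is always less than $e$ times the
percolation threshold $1/K$.\par
(3) The spectral statements in (1) and (2) hold for all weights as above. In
particular, taking $q=1$, no amount of such hopping disorder removes the
absolutely continuous spectrum of a regular tree.

The closest earlier results are the following. The measure $\mu_d$ has a
continuous part exactly when $d>1$ \cite{BSV}. Absolutely continuous spectrum
was obtained by Keller \cite{Ke} and Bordenave \cite{B} for offspring laws
close to a deterministic one, and by Arras and Bordenave \cite{AB} for the
Poisson law with $d$ sufficiently large. These proofs are perturbative, like
Klein's \cite{K} for the Anderson model. The non-perturbative criterion of
\cite{AW} needs a random potential with a density. See also \cite{BO} for
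quantum percolation on regular trees. Coste and Salez \cite{CS} proved that
$$
\mu_d([-\eps,\eps])-\mu_d(\{0\})=o(\eps)
$$
holds for $d<e$ and fails for $d>e$. The failure does not produce an absolutely
continuous part, since it is compatible with a singular measure, and the atoms
of $\mu_d$ are dense \cite{S}. Their result for $d<e$ does show that the
threshold $e$ cannot be lowered in the second statement of (1). We do not
determine whether there is absolutely continuous spectrum away from zero when
$d\leq e$, and we do not show that our set of energies contains an interval.

Our $\Pi$ is a weighted analogue of an operator of Allard and Froese \cite{AF}. On the binary
tree they write $L=\Pi+\Pi^*$, where $\Pi$ moves a function one step outward.
The identity $\Pi^*\Pi=2I$ makes $[\Pi^*,\Pi]$ a multiple of the projection
onto the Haar vectors, and this underlies their Mourre estimate. On a random
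tree the identity fails. We restore it by a change of weights, after which
$L-E$ becomes $\Pi+\Pi^*-E\gamma$. A small energy thus acts as a weak potential,
however irregular the tree is. This potential does not decay, and we work with
$[\Pi^*,\Pi]$ itself. To control it we
adapt the argument of Aizenman, Sims and Warzel \cite{ASW}, who bound
fluctuations by a harmonic Lyapunov exponent. Our exponent is averaged along
the zero energy current. Path measures built from Green functions appear in
\cite{AS}. The function $M$ and the counting argument in Lemma \ref{l2} come
from Bordenave, Lelarge and Salez \cite{BLS}, the three types of vertices from
\cite{CS}, and the inequality in Lemma \ref{l4} is the concavity of the Bethe
entropy \cite{V}.

\bsk

\noindent {\bf The recursion and the condition (C)}

\bsk

Put $c_w=t_w^2$. We first recall why $L$ is almost surely essentially
self-adjoint on finitely supported functions (compare \cite{BLS}). Call $v$
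heavy if $\sum_{v\ra w}c_w>R$. For large $R$ we have
$\E(N;\,o\mbox{ heavy})<1$, so there is no infinite path of heavy vertices.
Hence $T$ is exhausted by finite subtrees $\Lambda$ containing $o$ such that no
edge leaves $\Lambda$ from a heavy vertex. If $L^*\phi=\pm i\phi$, then
$\|1_\Lambda\phi\|^2\leq\sqrt R\,\|\phi\|\,\|1_{\Lambda^c}\phi\|$, and so
$\phi=0$.

Let $T_1,\ldots,T_N$ be the weighted subtrees at the children of $o$, and let
$c_1,\ldots,c_N$ be the squared weights of the edges leading to them. A
quantity computed on $T_i$ carries the index $i$. The Schur complement formula
gives
\begin{equation}\label{rec}
\Gamma=-\Big(z+\sum_{i=1}^Nc_i\Gamma_i\Big)^{-1}.
\end{equation}
Since a tree is bipartite, $\mu$ is even. Thus $\Gamma(i\eps)=i\gamma^\eps$, where
\begin{equation}\label{recim}
\gamma^\eps=\int\frac{\eps\,d\mu(E)}{E^2+\eps^2}
=\Big(\eps+\sum_{i=1}^Nc_i\gamma^\eps_i\Big)^{-1}.
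\end{equation}
As $\eps\ra0$ we have $\eps\gamma^\eps\ra\alpha=\mu(\{0\})$ and
$\gamma^\eps/\eps\ra\beta=\int E^{-2}d\mu\leq\infty$. By (\ref{recim}),
$$
\alpha=\Big(1+\sum c_i\beta_i\Big)^{-1},\qquad
\beta=\Big(\sum c_i\alpha_i\Big)^{-1}.
$$
The type $\tau$ of the root is $+$ if $\alpha>0$, is $-$ if $\beta<\infty$, and
is $\star$ otherwise. The type of any other vertex is defined by the subtree of
its descendants. Note that $\gamma^\eps\ra\infty$ for type $+$, and
$\gamma^\eps\ra0$ for type $-$. The last display gives the rule
\begin{equation}\label{rule}
\begin{array}{l}
\mbox{a vertex is $+$ if and only if all its children are $-$,}\\
\mbox{a vertex is $-$ if and only if some child is $+$.}
\end{array}
\end{equation}

We will often adjoin a further independent pair $(c_0,T_0)$, distributed as the
others. There are then two symmetries.\par
(A) Given $N$, the pairs $(c_i,T_i)$, $0\leq i\leq N$, are exchangeable.\par
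(B) The law of $(c_0,T_0,T)$ is unchanged when $T_0$ and $T$ are interchanged.

Differentiation gives
\begin{equation}\label{Mprime}
M'(x)=\varphi'(1-x)\,(F(x)-x).
\end{equation}
Since $F(0)\geq0$, it follows that the point $x_0$ in (C) satisfies
$F(x_0)=x_0$, even if $x_0=0$.

\begin{lemma}\label{l1} Condition (C) holds for the Poisson$(d)$ law when
$d>e$. It holds for the binomial$(K,q)$ law when $K\geq2$ and (\ref{perc}) is
satisfied.
\end{lemma}

\noindent {\it Proof:} In the two cases $f(x)=e^{-dx}$ and $f(x)=(1-qx)^K$, so
$$
F'(x)=d^2e^{-dx-df(x)}\qquad\mbox{and}\qquad
F'(x)=K^2q^2\big((1-qx)(1-qf(x))\big)^{K-1}.
$$
As $f''>0$, the function $\log F'$ has negative second derivative on $(0,1)$.
By Rolle's theorem, $F(x)-x$ has at most three zeros in $[0,1]$, counted with
multiplicity.

Suppose that $|f'(x_*)|>1$, so that $F'(x_*)>1$. Since $F(0)\geq0$ and
$F(1)\leq1$, there is a zero $x_0$ in $[0,x_*)$ and another in $(x_*,1]$. All
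three zeros are therefore simple. So $F(x)-x$ is positive on $[0,x_0)$ and
negative on $(x_0,x_*)$, and $F'(x_0)<1$. Now (C) follows from (\ref{Mprime}).

In the Poisson case $y=|f'(x_*)|=dx_*$ solves $ye^y=d$, so $y>1$ when $d>e$. In
the binomial case put $y=1-qx_*$. Then $q=(1-y)/y^K$ and
$|f'(x_*)|=K(1-y)/y$. The latter exceeds $1$ when $y<K/(K+1)$, which is
(\ref{perc}). $\Box$

\medskip
From now on we assume (C).

\bsk

\noindent {\bf The Green function on the imaginary axis}

\bsk

In this section we show that type $\star$ occurs, and that for this type
$\gamma^\eps$ stays away from $0$ and $\infty$.

\begin{lemma}\label{l2} The types $+$, $-$ and $\star$ have probabilities
$x_0$, $1-f(x_0)$ and $f(x_0)-x_0>0$. Every limit in law of $\gamma^\eps$ in
$[0,\infty]$, along a sequence $\eps\ra0$, gives mass $x_0$ to $\infty$.
\end{lemma}

\noindent {\it Proof:} For $0\leq i\leq N$ put
$$
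a_i=\frac{c_i\gamma_i^\eps}{\eps+\sum_{j=0}^Nc_j\gamma_j^\eps},\qquad
b=1-\sum_{i=0}^Na_i,\qquad B(\eps)=\E\frac{b}{N+1}.
$$
By (\ref{recim}),
$a_0=c_0\gamma_0^\eps\gamma^\eps/(1+c_0\gamma_0^\eps\gamma^\eps)$, so $a_0$ is
unchanged by the interchange in (B).

Consider a random labelling of the vertices by $+,-,\star$ which obeys
(\ref{rule}), and for which the labelled subtrees $T_i$ are independent copies
of the labelled tree. Let $\ell$ be the label of the root and $x=\P(\ell=+)$.
By (\ref{rule}), $\P(\ell=-)=1-f(x)$ and $x=F(x)$. The probabilities of $+$ and
$-$ add up to at most one, so $x\leq f(x)$, that is, $x\leq x_*$.

Let $U$ be the event that $\ell_0,\ldots,\ell_N$ are all $-$, and $W$ the event
that at least two of them are $+$. Since $\Psi(s)=\E\,s^{N+1}/(N+1)$,
$$
\E\frac{1_U-1_W}{N+1}=\Psi(1-f(x))-\big(\Psi(1)-\Psi(1-x)-xf(x)\big)=M(x).
$$
Moreover $U=\{\ell_0=-,\ \ell=+\}$ and
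$W\cap\{\ell_0=+\}=\{\ell_0=+,\ \ell=-\}$. Using (A), then (B), then (A), we get
$$
\E\frac{1_U}{N+1}\sum_{i}a_i=\E\,a_01_U=\E\,a_01_{W\cap\{\ell_0=+\}}
=\E\frac{1_W}{N+1}\sum_{i:\ell_i=+}a_i .
$$
Now $b=b1_{U^c}+1_U-1_U\sum a_i$, and therefore
\begin{equation}\label{count}
B(\eps)=M(x)+\E\frac1{N+1}\Big(b\,1_{U^c}+1_W\Big(1-\sum_{i:\ell_i=+}a_i\Big)\Big).
\end{equation}
The last term is non-negative. We use this identity three times.

First, give the vertices of generation $k$ independent labels with
probabilities $x_0$, $1-f(x_0)$, $f(x_0)-x_0$, and label the earlier
generations by (\ref{rule}). Because $F(x_0)=x_0$, these laws are consistent in
$k$. Kolmogorov's extension theorem gives a labelling as above with $x=x_0$.
Hence $B(\eps)\geq M(x_0)$ for every $\eps$.

Second, label each vertex by its type. Off $U$ we have
$b\ra(1+\sum_{i=0}^Nc_i\beta_i)^{-1}=0$. On $W$ we have
$a_i\ra c_i\alpha_i/\sum_jc_j\alpha_j$, so the sum in (\ref{count}) tends to
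$1$. Thus $B(\eps)\ra M(\P(\tau=+))$. By the first step and (C),
$\P(\tau=+)=x_0$.

Third, suppose that $\gamma^\eps$ converges in law along a sequence. Pass to a
subsequence along which $(N,\gamma^\eps,(c_i,\gamma_i^\eps,a_i)_i)$ converges
jointly in law. Denote the limits of $\gamma^\eps$ and $\gamma_i^\eps$ by
$\gamma$ and $\gamma_i$. The $\gamma_i$ are independent copies of
$\gamma=(\sum_{i=1}^Nc_i\gamma_i)^{-1}$, and both symmetries persist. Use the
labels $+$, $-$, $\star$ for the value $\infty$, the value $0$, and the values in
between. They obey (\ref{rule}), so the computation leading to (\ref{count})
applies to the limit, with $x=\P(\gamma=\infty)$. In the limit $b=0$ off $U$,
and on $W$ we have $a_i=0$ whenever $\gamma_i<\infty$. Hence
$M(x)=\lim B(\eps)=M(x_0)$, and $x=x_0$. $\Box$

\begin{lemma}\label{l3} There are $C$ and $\eps_0>0$ such that, for
$\eps\leq\eps_0$ and $s>0$,
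$$
\P\big(\tau=\star,\ |\log\gamma^\eps|>s\big)\leq Cs^{-2}.
$$
\end{lemma}

\noindent {\it Proof:} Choose $\theta$ and $\kappa\in(0,1)$ with
$F'(x_0)<\theta<\kappa^4$. Let $\eps\leq1$, and put
$$
u(s)=\P(\tau\neq+,\ \gamma^\eps>e^s),\qquad
v(s)=\P(\tau\neq-,\ \gamma^\eps<e^{-s}).
$$
The probability that $\log N$ or one of $|\log c_1|,\ldots,|\log c_N|$ exceeds
$(1-\kappa)s/3$ is at most $Cs^{-2}$. Outside this event, and for large $s$,
(\ref{recim}) has two consequences. If $\gamma^\eps>e^s$, then every
$\gamma_i^\eps<e^{-\kappa s}$. If $\gamma^\eps<e^{-s}$, then some
$\gamma_i^\eps>e^{\kappa s}$. Together with (\ref{rule}) and Lemma \ref{l2},
this gives
\begin{eqnarray*}
x_0+u(s)&\leq&\varphi\big(1-f(x_0)+v(\kappa s)\big)+Cs^{-2},\\
1-f(x_0)+v(s)&\leq&1-f\big(x_0+u(\kappa s)\big)+Cs^{-2}.
\end{eqnarray*}
Since $\varphi$ is increasing and Lipschitz, we obtain, with a new constant,
$$
u(s)\leq F\big(x_0+u(\kappa^2s)\big)-F(x_0)+Cs^{-2}.
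$$

Next, $\lim_{s\ra\infty}\limsup_{\eps\ra0}u(s)=0$. Indeed
$\gamma^\eps\ra\infty$ on $\{\tau=+\}$, so otherwise some limit law would give
mass greater than $x_0$ to $\infty$. Hence there are $s_0$ and $\eps_0$ such
that, for $s\geq s_0$ and $\eps\leq\eps_0$,
$$
s^2u(s)\leq\theta\kappa^{-4}\,(\kappa^2s)^2u(\kappa^2s)+C.
$$
The supremum of $s^2u(s)$ over $s>0$ is finite, because
$\gamma^\eps\leq1/\eps$. It is therefore at most the larger of $s_0^2$ and
$C/(1-\theta\kappa^{-4})$. Finally $v(s)\leq m\,u(\kappa s)+Cs^{-2}$ for large
$s$. $\Box$

\bsk

\noindent {\bf The operator $\Pi$}

\bsk

Let $\P_\star$ and $\E_\star$ denote probability and expectation given
$\tau=\star$. By (\ref{rule}), the root then has no child of type $+$, and has
$n\geq1$ children of type $\star$. We number these $1,\ldots,n$. The recursion
becomes
\begin{equation}\label{core}
\Gamma=-\Big(\zeta+\sum_{i=1}^nc_i\Gamma_i\Big)^{-1},\qquad
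\zeta=z+\sum_{j:\tau_j=-}c_j\Gamma_j.
\end{equation}
Here the pairs $(c_i,T_i)$ are i.i.d.\ and independent of $(n,\zeta)$, each
$T_i$ has law $\P_\star$, and $c_i$ is independent of $T_i$. Since $m>1$, we
have $\P_\star(n\geq2)>0$. From now on the adjoined tree $T_0$ also has law
$\P_\star$. Then (A) and (B) hold with $n$ in place of $N$.

\begin{lemma}\label{l4} As $\eps\ra0$, $\log\gamma^\eps$ converges in
$L^1(\P_\star)$ to a limit $\log\gamma$, and
\begin{equation}\label{zero}
\gamma\sum_{i=1}^nc_i\gamma_i=1.
\end{equation}
\end{lemma}

\noindent {\it Proof:} By Lemma \ref{l3} the family $\log\gamma^\eps$ is
uniformly integrable, and $\zeta(i\eps)\ra0$ almost surely. So it is enough to
show that $\log \gamma^\eps$ is Cauchy in probability. Let $(\gamma,\gamma')$ be
a limit in law of $(\gamma^\eps,\gamma^{\eps'})$ along sequences
$\eps,\eps'\ra0$. We must prove that $\gamma=\gamma'$.

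Both logarithms are integrable. By (\ref{core}) we may realize
$(\gamma,\gamma')$ by applying (\ref{zero}) to each component of independent
copies $(\gamma_i,\gamma_i')$. Adjoin one more copy with index $0$, and put
$$
g=\Big(\sum_{j=0}^nc_j\gamma_j\Big)^{-1}=\frac{\gamma}{1+c_0\gamma_0\gamma},
\qquad \tilde g=\frac{\gamma_0}{1+c_0\gamma_0\gamma},\qquad a_i=c_i\gamma_i\,g.
$$
Define $g'$, $\tilde g'$ and $a_i'$ in the same way. The interchange in (B)
fixes $a_0$ and exchanges $g$ with $\tilde g$, and $a_0(1-a_0)=c_0g\tilde g$. By
(B) and (A),
$$
\E\,(a_0-a_0')\log\frac{a_0(1-a_0)}{a_0'(1-a_0')}
=2\,\E\,(a_0-a_0')\log\frac g{g'}
=2\,\E\,\frac{\log(g/g')}{n+1}\sum_{i=0}^n(a_i-a_i').
$$
The right side is zero, since $a$ and $a'$ are probability vectors. Put
$y=a-a'$ and $a(s)=a'+sy$. Applying (A) to the left side, we find
\begin{equation}\label{bethe}
\E\,\frac1{n+1}\int_0^1\sum_{i=0}^n
\Big(\frac{y_i^2}{a_i(s)}-\frac{y_i^2}{1-a_i(s)}\Big)\,ds=0.
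\end{equation}

Fix $s$, and let $Z=\sum_jy_j^2/a_j(s)$. By the Cauchy--Schwarz inequality,
$$
y_i^2=\Big(\sum_{j\neq i}y_j\Big)^2\leq(1-a_i(s))\Big(Z-\frac{y_i^2}{a_i(s)}\Big).
$$
This rearranges to $y_i^2/(1-a_i(s))\leq a_i(s)Z$. Summing over $i$ shows that
the sum in (\ref{bethe}) is non-negative. It vanishes only if, for each $i$,
the ratios $y_j/a_j(s)$ with $j\neq i$ are all equal. When $n\geq2$ this forces
$y=0$.

Thus $a=a'$ almost surely on $\{n\geq2\}$, and on this event
$\gamma_0'/\gamma_0=\gamma_1'/\gamma_1$. These two ratios are i.i.d.\ and
independent of $n$. Hence $\gamma'/\gamma$ is a constant. By (\ref{zero}) the
constant is its own reciprocal, so it is $1$. $\Box$

\medskip
Let $T_\star$ be the connected component of the root among the vertices of type
$\star$. Lemma \ref{l4} attaches a number $\gamma_v$ to each of its vertices.
For $v\ra w$ in $T_\star$ define
$$
p_w=\gamma_vc_w\gamma_w,\qquad(\Pi\phi)(w)=\sqrt{p_w}\,\phi(v),
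$$
and set $(\Pi\phi)(o)=0$. By (\ref{zero}) the $p_w$ add up to one over the
children of each vertex. If $L_\star$ is the restriction of $L$ to $T_\star$,
and $\gamma$ acts by multiplication, we therefore have
$$
\Pi^*\Pi=I,\qquad\gamma^{1/2}(L_\star-E)\,\gamma^{1/2}=\Pi+\Pi^*-E\gamma
$$
on finitely supported functions. This is the structure found in \cite{AF} for
the binary tree. In particular $[\Pi^*,\Pi]=I-\Pi\Pi^*$ is the projection onto
$\ker\Pi^*$. For a vector $\xi$ supported on the children of the root, with
entries $\xi_i=\sqrt{p_i}\,h_i$,
\begin{equation}\label{comm}
\lan\xi,[\Pi^*,\Pi]\xi\ran=\sum_{i=1}^np_i|h_i|^2-\Big|\sum_{i=1}^np_ih_i\Big|^2
=\frac12\sum_{i,j=1}^np_ip_j|h_i-h_j|^2.
\end{equation}

\bsk

\noindent {\bf The commutator estimate}

\bsk

Let $\Im z>0$, and write $Y=\Im\Gamma(z)$. By (\ref{core}),
\begin{equation}\label{current}
Y=|\Gamma|^2J,\qquad J=\Im\zeta+\sum_{i=1}^nc_iY_i.
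\end{equation}
We test the commutator on the vector with entries $\xi_i=\sqrt{c_iY_i}$, and define
$$
Q(z)=\frac{\Im\zeta+\lan\xi,[\Pi^*,\Pi]\xi\ran}{J}
=1-\frac1J\Big(\sum_{i=1}^n\sqrt{p_ic_iY_i}\Big)^2.
$$
The average of $Q$ will be taken with a weight. As before, let
$a_i=c_i\gamma_i/\sum_{j=0}^nc_j\gamma_j$, and put
$$
\lambda=a_0(1-a_0)=\frac{c_0\gamma_0\gamma}{(1+c_0\gamma_0\gamma)^2}.
$$
This weight does not depend on $z$, and $0<\lambda\leq1/4$. For $1\leq i\leq n$
we have $a_i=(1-a_0)p_i$, so $\lambda p_i=a_0a_i$.

\begin{lemma}\label{l5} The function
$$
D(z)=2\,\E_\star\Big(\lambda\log\frac{\gamma}{|\Gamma(z)|}\Big)
$$
is harmonic in the upper half plane, $D(i\eps)\ra0$ as $\eps\ra0$, and
$$
0\leq\E_\star\big(\lambda\,Q(z)\big)\leq D(z).
$$
\end{lemma}

\noindent {\it Proof:} With $\eta=\Im z$, (\ref{rec}) gives
$$
\Big(|z|+\eta^{-1}\sum_{i=1}^Nc_i\Big)^{-1}\leq|\Gamma|\leq\eta^{-1},\qquad
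\eta|\Gamma|^2\leq Y\leq\eta^{-1}.
$$
So $\log|\Gamma|$ and $\log Y$ are dominated by an integrable random variable,
locally uniformly in $z$. Hence $D$ is harmonic. The limit $D(i\eps)\ra0$
follows from Lemma \ref{l4}.

Put $r=Y/\gamma$. Exchanging the indices $0$ and $i$ by (A), and then using
(B), we obtain
$$
\E_\star\,\lambda\sum_{i=1}^np_i\log r_i
=\E_\star\sum_{i=1}^na_0a_i\log r_0
=\E_\star\,\lambda\log r_0=\E_\star\,\lambda\log r.
$$
The same computation with $|\log r|$ shows that all terms are absolutely
convergent. By (\ref{current}),
\begin{equation}\label{ratio}
\frac{\gamma^2}{|\Gamma|^2}=\frac{\gamma J}{r}.
\end{equation}
Therefore
$$
D(z)=\E_\star\,\lambda\Big(\log(\gamma J)-\sum_{i=1}^np_i\log r_i\Big).
$$
Since $p_ir_i=\gamma c_iY_i$, Jensen's inequality gives
$$
\sum_{i=1}^np_i\log r_i\leq\log\Big(\sum_{i=1}^np_i\sqrt{r_i}\Big)^2
=\log\big(\gamma J(1-Q)\big).
$$
Thus $D\geq\E_\star(-\lambda\log(1-Q))\geq\E_\star\lambda Q$. Finally $Q\geq0$
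by (\ref{comm}). $\Box$

\medskip
We must also control the subtrees of type $-$, which enter through $\zeta$. Put
$$
H(z)=D(z)+\E\Big(1-\Re\frac1{1-i\Gamma(z)}\ ;\ \tau=-\Big).
$$
Since $\Re(1-i\Gamma)>1$, the second term is non-negative, bounded and
harmonic. It tends to zero along a sequence of points $z$ exactly when
$\Gamma(z)\ra0$ in probability on $\{\tau=-\}$. This is the case for $z=i\eps$.
Hence $H$ is a non-negative harmonic function with $H(i\eps)\ra0$.

\begin{lemma}\label{l6} Suppose that $\Im z_k>0$, $z_k\ra0$ and $H(z_k)\ra0$.
Then $\Gamma(z_k)/\gamma\ra i$ in $\P_\star$-probability.
\end{lemma}

\noindent {\it Proof:} All limits of random variables are in probability, as
$k\ra\infty$. We have $\zeta\ra0$, and $Q\ra0$ by Lemma \ref{l5}. We will use
the following consequence of Fubini's theorem. If the difference of two i.i.d.\
variables, depending on $k$, tends to zero, then there are non-random numbers
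whose difference from either variable tends to zero.

Let $\tilde p_i=c_iY_i/J$, so that $\sum\tilde p_i\leq1$. Then
$$
\sum_{i=1}^n\big(\sqrt{p_i}-\sqrt{\tilde p_i}\big)^2\leq2-2\sqrt{1-Q}\ra0.
$$
The $p_i$ are positive and do not depend on $k$. Hence
$r_i/(\gamma J)=\tilde p_i/p_i\ra1$ for $1\leq i\leq n$. In particular
$\log r_1-\log r_2\ra0$ on $\{n\geq2\}$. Since $r_1$ and $r_2$ are i.i.d.\ and
independent of $n$, there are constants $\rho_k>0$ with $r_1/\rho_k\ra1$. Then
$\gamma J/\rho_k\ra1$. Also $r/\rho_k\ra1$, because $r$ has the same law as
$r_1$. By (\ref{ratio}), the variable $h=\Gamma/\gamma$ satisfies $|h|\ra1$.

In terms of $h$, the recursion (\ref{core}) reads
\begin{equation}\label{phase}
-\frac1h=\gamma\zeta+\sum_{i=1}^np_ih_i.
\end{equation}
So $|\sum p_ih_i|\ra1$, while each $|h_i|\ra1$. The commutator (\ref{comm})
therefore tends to zero, and $h_1-h_2\ra0$ on $\{n\geq2\}$. As before, there are
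constants $\omega_k$ with $h-\omega_k\ra0$. We may take $\Im\omega_k\geq0$, and
$|\omega_k|\ra1$. Now (\ref{phase}) gives $\omega_k+1/\omega_k\ra0$, so
$\omega_k\ra i$. $\Box$

\medskip
It remains to pass to the real axis. Both $\Gamma$ and $-1/\Gamma$ map the upper
half plane to itself. So, by Fubini's theorem, for almost every $E$ the limit
$\Gamma(E+i0)$ almost surely exists and is finite and non-zero. We consider only
such $E$.

\begin{theorem}\label{t7} Assume (C). For every $\delta>0$ the non-random set
$$
\Sigma_\delta=\Big\{E:\ \P_\star\big(|\Gamma(E+i0)/\gamma-i|>\delta\big)\leq\delta\Big\}
$$
satisfies
$$
\lim_{\eps\ra0}\frac{|\Sigma_\delta\cap[-\eps,\eps]|}{2\eps}=1.
$$
Almost surely on the event that $T$ is infinite, $\Im\Gamma(E+i0)>0$ for almost
every $E\in\Sigma_{1/2}$. In particular, $L$ has absolutely continuous spectrum.
\end{theorem}

\noindent {\it Proof:} By Lemma \ref{l6} there is $\delta'>0$ such that
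$$
|z|<\delta'\ \mbox{ and }\ H(z)<\delta'\quad\mbox{imply}\quad
\P_\star\big(|\Gamma(z)/\gamma-i|>\delta\big)\leq\delta.
$$
The non-negative harmonic function $H$ has boundary values almost everywhere.
Take $z=E+i\eta$ and let $\eta\ra0$. Fatou's lemma shows that $\Sigma_\delta$
contains almost every $E$ with $|E|<\delta'$ and $H(E+i0)<\delta'$. By the
Poisson representation of $H$,
$$
\frac1{2\eps}\int_{-\eps}^{\eps}H(E+i0)\,dE
\leq\int\frac{\eps\,H(E+i0)}{E^2+\eps^2}\,dE\leq\pi H(i\eps)\ra0.
$$
The first assertion now follows from Markov's inequality.

Let $E\in\Sigma_{1/2}$, and let $s$ be the probability that
$\Im\Gamma(E+i0)=0$. We have $\Im\Gamma(E+i0)\geq\gamma/2$ with
$\P_\star$-probability at least $1/2$, so $s<1$. At $E+i0$, (\ref{rec}) gives
$$
\Im\Gamma=|\Gamma|^2\sum_{i=1}^Nc_i\Im\Gamma_i.
$$
Thus $\Im\Gamma$ vanishes exactly when all the $\Im\Gamma_i$ do, and
$s=\varphi(s)$. The only solution in $[0,1)$ is the extinction probability. If
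$T$ is finite, then $\Gamma(E+i0)$ is real. Hence $\Im\Gamma(E+i0)>0$ almost
surely when $T$ is infinite. An application of Fubini's theorem completes the
proof. $\Box$

\medskip
The statements (1), (2) and (3) of the introduction follow from this theorem
and Lemma \ref{l1}. For (1), note that the density of the absolutely continuous
part of $\mu_d$ is at least $\pi^{-1}\E\Im\Gamma(E+i0)$. This is bounded below on
$\Sigma_{1/2}$, by the estimate $\Im\Gamma\geq\gamma/2$ just used. For (2), the
cluster of a vertex consists of that vertex joined to at most $K+1$ independent
binomial Galton--Watson trees. By (\ref{rec}), its Green function has positive
imaginary part at almost every $E\in\Sigma_{1/2}$ as soon as one of these trees
is infinite. For (3), condition (C) does not involve the weights.

\end{document}
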